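\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\data}{\texttt{data}}

\title[Double phase problems beyond the Schauder threshold]{The Singular Set in Double Phase Problems\\ beyond the Schauder Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G(t)=t^p$ with $p>1$, or $G(t)=t\log(1+t)$ and $p=1$. Scalar and vectorial minimizers of
$$w\mapsto\int_\Omega\big[G(|Dw|)+a(x)|Dw|^q\big]\,dx,\qquad 0\le a\in C^{0,\alpha},\quad\Omega\subset\R^n,$$
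have H\"older continuous gradient outside a closed set of dimension at most $n-p\alpha/(q-p)$, provided $(n-1-p)q\le p(n-1+\alpha)$. For all larger $q$ the singular set can have positive measure. When $q>p+\alpha\max\{1,(p-1)/(n-1)\}$ the dimension bound is optimal, and we also find the optimal bound for bounded minimizers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks what is left of Schauder theory for double phase integrals when the exponents are too far apart for minimizers to be regular everywhere. We show that the theory survives outside a small closed set up to a second threshold, and we compute both this threshold and the size of the set. The integrals are
\begin{equation}\label{F}
w\mapsto\F(w,\Omega):=\int_\Omega H(x,|Dw|)\,dx,\qquad H(x,t):=\cc(x)G(t)+a(x)t^q,
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, and $w\colon\Omega\to\R^N$, $N\ge1$. The two models for $G$ are
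\begin{equation}\label{models}
G(t)=t^p\ \text{ with }1<p<q,\qquad\quad G(t)=t\log(1+t)\ \text{ with }p:=1<q.
\end{equation}
The first gives Zhikov's functional \cite{Z}. The second gives the functional with nearly linear growth studied by De Filippis \& Mingione \cite{DM}. The coefficients satisfy
\begin{equation}\label{coeff}
a\ge0,\qquad \cc\ge1/L,\qquad \|a\|_{C^{0,\alpha}}+\|\cc\|_{C^{0,\alpha_0}}\le L
\end{equation}
for some $\alpha,\alpha_0\in(0,1]$ and $L\ge1$.

Minimizers have H\"older continuous gradient when
\begin{equation}\label{gap}
\frac qp<1+\frac\alpha n.
\end{equation}
For $p>1$ this is due to Colombo \& Mingione \cite{CM1}; see \cite{BCM,HO} for the limit case and for extensions. At nearly linear growth it is the main result of \cite{DM}, recently extended to systems by De Filippis, De Filippis \& H\"ast\"o \cite{DDH}. General scalar integrals are treated in \cite{DM2}. For bounded minimizers it suffices that $q\le p+\alpha$ when $p>1$ \cite{CM2}, and that $q<1+\alpha$ in the scalar, nearly linear case \cite{DDP}.

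Some restriction is necessary. Following the examples in \cite{Z,ELM,FMM}, Balci, Diening \& Surnachev \cite{BDS1} showed, for $p>1$, that the Lavrentiev phenomenon can occur as soon as
\begin{equation}\label{q0}
q>q_0:=p+\alpha\max\Big\{1,\frac{p-1}{n-1}\Big\}.
\end{equation}
Fonseca, Mal\'y \& Mingione \cite{FMM} constructed scalar minimizers whose non-Lebesgue points form a set of dimension close to $n-p$, the largest value possible for a $W^{1,p}$-function; see also \cite{BDS2,DDP}. However, the bound $n-p$ says nothing about the set where Schauder theory fails. This is the \emph{singular set}
$$\Sigma_u:=\{x\in\Omega: u\text{ is not Lipschitz continuous in any neighbourhood of }x\}.$$
It is relatively closed. To our knowledge, in the range \eqref{q0} it was not even known whether $\Sigma_u$ is negligible. The partial regularity theory for double phase systems in \cite{Ok} assumes $q/p\le1+\alpha/n$, while results allowing a larger gap, such as \cite{Sch}, concern autonomous integrals. Our first theorem settles this question.

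\begin{theorem}[Partial Schauder theory]\label{t1}
Let $G$ be as in \eqref{models}.
\begin{enumerate}
\item[(i)] Assume \eqref{coeff} and
\begin{equation}\label{P}
(n-1-p)\,q\le p\,(n-1+\alpha).
\end{equation}
If $u$ is a local minimizer of $\F$, then $Du$ is locally H\"older continuous in $\Omega\setminus\Sigma_u$ and
\begin{equation}\label{dim}
\dimH\Sigma_u\le n-\frac{p\alpha}{q-p}.
\end{equation}
If the right-hand side is negative, then $\Sigma_u$ is empty.
\item[(ii)] Let $q>q_0$ and $s<n-p\alpha/(q-p)$. There are a coefficient $0\le a\in C^{0,\alpha}$ and a bounded scalar local minimizer $u$ with $\dimH\Sigma_u>s$.
\item[(iii)] Suppose that \eqref{P} fails, and let $\eps>0$. There are a coefficient $0\le a\in C^{0,\alpha}$ and a scalar local minimizer on the unit cube which is unbounded near every point of a set of measure larger than $1-\eps$.
\end{enumerate}
\end{theorem}

In all our examples $\cc\equiv1$. Condition \eqref{P} is void when $p\ge n-1$, and so in particular in the plane. The right-hand side of \eqref{dim} is negative exactly when \eqref{gap} holds, and \eqref{gap} implies \eqref{P}. Thus the Schauder theorems for \eqref{F}--\eqref{models} under \eqref{gap} are the special case of \eqref{dim} in which no room is left for singularities. For the functional of \cite{DM} we obtain:

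\begin{corollary}[Nearly linear growth]\label{c1}
Consider the functionals
$$w\mapsto\int_\Omega\big[\cc(x)|Dw|\log(1+|Dw|)+a(x)|Dw|^q\big]\,dx$$
under \eqref{coeff}. Their local minimizers are all $C^1$-regular outside a relatively closed null set if and only if $(n-2)q\le n-1+\alpha$. In that case $\dimH\Sigma_u\le n-\alpha/(q-1)$, and this bound is optimal when $q>1+\alpha$.
\end{corollary}

The minimizers in Theorem \ref{t1}(iii) have unbounded boundary values. For bounded minimizers partial regularity lasts longer, and the dimension passes through a second regime before reaching $n$.

\begin{theorem}[Bounded minimizers]\label{t2}
Let $G$ be as in \eqref{models} and let $q>q_0$. The supremum of $\dimH\Sigma_u$, over all admissible coefficients and all bounded local minimizers $u$, equals
\begin{equation}\label{dimb}
\min\Big\{n,\ \max\Big\{n-\frac{p\alpha}{q-p},\ 1+\frac{(n-1-p)\,q}{p+\alpha}\Big\}\Big\}.
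\end{equation}
If $(n-1-p)q>(n-1)(p+\alpha)$, there is a scalar Dirichlet problem with Lipschitz boundary datum whose minimizer is bounded, and is discontinuous at every point of a set of positive Lebesgue measure.
\end{theorem}

Discontinuity means that the essential oscillation on small balls does not tend to zero. The number in \eqref{dimb} is always larger than $n-p$. As an illustration, take $n=3$, $\alpha=1$ and $G(t)=t\log(1+t)$. The optimal dimension for bounded minimizers is $3-1/(q-1)$ when $2<q\le3$, and $1+q/2$ when $3\le q\le4$. When $q>4$ the discontinuities can fill a set of positive volume.

\subsection{General statements}
Theorems \ref{t1} and \ref{t2} hold, and will be proved, for a wider class of functions $G$. We assume $1\le p<q$ and $G\in C^1([0,\infty))\cap C^3((0,\infty))$, with $G(0)=G'(0)=0$, $G'>0$ on $(0,\infty)$, $G(t)/t\to\infty$ as $t\to\infty$, and
\begin{equation}\label{G}
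\begin{cases}
\ \dfrac1{L\log^L(3+t)}\le\dfrac{tG''(t)}{G'(t)}\le L,\qquad t|G'''(t)|\le LG''(t)&\text{for }t>0,\\[3mm]
\ t^p/L\le G(t)\le Lt^p\log^L(3+t)&\text{for }t\ge1.
\end{cases}
\end{equation}
Both models in \eqref{models} satisfy these conditions. We write $\data:=(n,N,p,q,\alpha,\alpha_0,L)$.

A \emph{local minimizer} is a map $u\in W^{1,1}_{\rm loc}(\Omega;\R^N)$ with $H(\cdot,|Du|)\in L^1_{\rm loc}(\Omega)$ such that $\F(u,U)\le\F(w,U)$ whenever $U\Subset\Omega$ is open and $w-u\in W^{1,1}(U;\R^N)$ has compact support in $U$. We do not assume that $u$ can be approximated in energy by smooth maps.

The positive results follow from a regularity criterion involving the exponents
\begin{equation}\label{betas}
\beta_1:=\frac{p\alpha}{q-p},\qquad\quad\beta_2:=n-1-\frac{(n-1-p)\,q}{p+\alpha}.
\end{equation}
Here and below, $Q_r(x_0):=x_0+(-r,r)^n$.

\begin{theorem}\label{t3}
Let $u$ be a local minimizer of $\F$ under \eqref{coeff} and \eqref{G}. Then $Du$ is locally H\"older continuous in $\Omega\setminus\Sigma_u$. Suppose in addition that one of the following cases occurs:
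\begin{enumerate}
\item[(a)] \eqref{P} holds; we then set $\beta_*:=\beta_1$;
\item[(b)] \eqref{P} fails, $u\in L^\infty(\Omega;\R^N)$ and $\beta_2>0$; we then set $\beta_*:=\min\{\beta_1,\beta_2\}$.
\end{enumerate}
For every $\beta\in(0,\beta_*)$ there is $r_0>0$, depending only on $\data$, on $\beta$ and, in case {\rm(b)}, on $\|u\|_{L^\infty}$, with the following property. If $r\le r_0$ and $Q_r(x_0)\Subset\Omega$, then
$$\fint_{Q_r(x_0)}H(x,|Du|)\,dx\le r^{-\beta}\quad\Longrightarrow\quad H(\cdot,|Du|)\le r^{-\beta_*}\ \text{ a.e.\ in }Q_{r/2}(x_0).$$
\end{theorem}

The closest earlier result is \cite[Theorem 1.2]{BCM}. It gives gradient regularity for $p>1$ when $u$ is known in advance to be in $C^{0,\gamma}$ and $q<p+\alpha/(1-\gamma)$. Theorem \ref{t3} replaces this information at all points and scales by a bound on the energy of one cube.

\subsection{Techniques}
Regularity proofs for \eqref{F} usually begin by mollifying the minimizer, as in \cite{Z,ELM}, and letting the mollification radius go to zero. The Lavrentiev phenomenon makes this limit unusable here. We therefore stop at the radius $R^{1+\kappa}$ on a cube of size $R$. When the mean energy is below $R^{-\beta}$ with $\beta<\beta_1$, freezing the coefficients at this radius costs only a positive power of $R$.

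The mollified map must then be glued back to $u$. We do this across well chosen boundaries of cubes, an idea used in \cite{FMa,BS,HS}. The cost is controlled by a double phase Poincar\'e inequality in dimension $n-1$, which is where \eqref{P} and $\beta_2$ come from. The outcome is that the \emph{energy density} of $u$, after averaging, is close in $L^1$ to a subsolution of a linear equation.

We then show that the supremum of the local averages of the energy density grows at most by a factor $1+R^{\eps/2}$ when the averaging radius passes from $R^{1+\eps}$ to $R^{(1+\eps)^2}$. These factors have a finite product, and the Lipschitz bound follows. Comparison at scales related by a power goes back to \cite{KM} and is central in \cite{DM}. Our iteration needs no fractional estimates or potentials, and it absorbs the logarithmic nonuniform ellipticity.

Three constructions prove optimality. The first takes the product of the two types of Cantor sets used in \cite{FMM,BDS1}, one in a hyperplane and one on a line. The second is a tree of thin tubes on which $a>0$. The tubes carry the boundary value into the domain at almost no cost. The third uses parallel tubes, and is related to the examples of Giaquinta \cite{Gia} and Marcellini \cite{Mar}, which blow up along a line.

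\section{Preliminaries}

\subsection{Notation}
We set $m:=n-1$. The letter $c$ stands for positive constants that may change from line to line. Unless otherwise stated they depend only on $\data$. We write $(f)_U:=\fint_Uf\,dx$ and $\av f\ell(x):=(f)_{Q_\ell(x)}$. These moving averages commute with each other and with derivatives. For $f\ge0$ and concentric cubes,
\begin{equation}\label{avg}
\int_{Q_r}f\,dx\le\int_{Q_{r+\ell}}\av f\ell\,dx,\qquad\int_{Q_r}\av f\ell\,dx\le\int_{Q_{r+\ell}}f\,dx.
\end{equation}
For Sobolev maps we have, almost everywhere,
\begin{equation}\label{avgP}
|f-\av f\ell|(x)\le\sqrt n\,\ell\fint_{Q_\ell(0)}\int_0^1|Df(x+\tau y)|\,d\tau\,dy.
\end{equation}
By \eqref{G}, $G$ is strictly convex, $G$ and $G'$ are doubling, and $G(t)\le tG'(t)\le(L+1)G(t)$.

\subsection{Auxiliary results}
Let $\psi\in C^1([0,\infty))\cap C^3((0,\infty))$ satisfy $\psi(0)=\psi'(0)=0$ and
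\begin{equation}\label{unif}
0<\psi'(t)/\Lambda\le t\psi''(t)\le\Lambda\psi'(t),\qquad t|\psi'''(t)|\le\Lambda\psi''(t)\qquad(t>0).
\end{equation}
For $z,z_0\in\R^{N\times n}$ put $V(z):=(\psi'(|z|)/|z|)^{1/2}z$ and
$$\mathcal B_\psi(z,z_0):=\psi(|z|)-\psi(|z_0|)-\psi'(|z_0|)\frac{z_0}{|z_0|}\cdot(z-z_0)\ge0.$$
We use two known facts. First, by \cite{DE}, with constants depending on $\Lambda$,
\begin{equation}\label{equiv}
\mathcal B_\psi(z,z_0)\approx|V(z)-V(z_0)|^2\approx\psi''(|z|+|z_0|)\,|z-z_0|^2.
\end{equation}
Second, by Diening, Stroffolini \& Verde \cite{DSV}, a minimizer $v$ of $\int\psi(|Dw|)\,dx$ in a ball $B_R$ is of class $C^1$ in $B_R$, and on concentric balls
\begin{equation}\label{decay}
\fint_{B_\rho}|V(Dv)-(V(Dv))_{B_\rho}|^2\,dx\le c\Big(\frac\rho R\Big)^\sigma\fint_{B_R}\psi(|Dv|)\,dx,\qquad0<\rho\le R,
\end{equation}
where $c,\sigma>0$ depend on $n,N,\Lambda$.

The point of the next lemma is that the first term on the right has coefficient one.

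\begin{lemma}\label{sub}
Let $A$ be a measurable symmetric matrix field on $Q_R$ with eigenvalues in $[1/K,L_1]$, where $K,L_1\ge1$. Let $0\le h\in W^{1,2}_{\rm loc}(Q_R)\cap L^1(Q_R)$ be continuous and satisfy $\operatorname{div}(ADh)\ge0$ weakly. Then, for $0<\rho\le R/8$,
$$\sup_{Q_{R/8}}h\le\sup_{Q_{R/4}}\av h\rho+c(n,L_1)K^{\vartheta}\,\frac\rho R\,(h)_{Q_R},\qquad\vartheta\equiv\vartheta(n).$$
\end{lemma}

\begin{proof}
Non-negative subsolutions $f$ satisfy $\int\eta^2|Df|^2\le4KL_1\int f^2|D\eta|^2$ for cut-off functions $\eta$. In Moser's iteration the constant $K$ enters with summable exponents, so $\sup_{Q_{r/2}}f\le cK^{\vartheta_0}(f)_{Q_r}$ with $\vartheta_0\equiv\vartheta_0(n)$. These two inequalities and \eqref{avgP} give
$$\fint_{Q_{R/4}}|h-\av h\rho|\,dx\le c\rho\fint_{Q_{3R/8}}|Dh|\,dx\le cK^{1/2}\frac\rho R\sup_{Q_{R/2}}h\le cK^{\vartheta_0+1/2}\frac\rho R(h)_{Q_R}.$$
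Let $k:=\sup_{Q_{R/4}}\av h\rho$. The subsolution $(h-k)_+$ is at most $|h-\av h\rho|$ in $Q_{R/4}$, and we apply the sup estimate to it.
\end{proof}

\subsection{A double phase Poincar\'e inequality}
The proof below uses Maz'ya's truncation method \cite{Maz}. This allows us to include both $p=1$ and the case of equality in \eqref{P}.

\begin{lemma}\label{poinc}
Let $P\subset\R^m$ be a cube of side $\ell$, and let $b\ge0$ satisfy $[b]_{C^{0,\alpha}(P)}\le L$. Let $0\le f\in W^{1,p}(P)$ vanish on at least half of $P$, and set $I:=\int_P|Df|^p$. Then
$$\int_Pb\,(f/\ell)^q\le c\int_Pb\,|Df|^q+c\,\Theta\,I,$$
where
\begin{enumerate}
\item[(a)] $\Theta=\ell^\alpha(\ell^{-m}I)^{(q-p)/p}$ if \eqref{P} holds;
\item[(b)] $\Theta=\ell^{-q}I^{(p+\alpha)/(m-p)}$ if \eqref{P} fails and $f$ is bounded. In this case $c$ also depends on an upper bound for $\|f\|_{L^\infty}$.
\end{enumerate}
\end{lemma}

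\begin{proof}
For $k\in\mathbb Z$ let $f_k:=\min\{(f-2^k)_+,2^k\}$, $A_k:=\{f>2^k\}$ and $S_k:=A_k\setminus A_{k+1}$. Suppose $|A_k|>0$. Since $2|A_k|\le\ell^m$, we can divide $P$ into congruent cubes $P'$ of side $r_k\le\ell$ with $2|A_k|\le r_k^m\le2^{m+1}|A_k|$. The function $f_k$ vanishes on at least half of each $P'$. We use $b\le\inf_{P'}b+cr_k^\alpha$, the bound $f_k\le2^k$, and Poincar\'e's inequality with exponents $q$ and $p$:
\begin{align*}
\int_{P'}bf_k^q&\le\inf_{P'}b\int_{P'}f_k^q+cr_k^\alpha2^{k(q-p)}\int_{P'}f_k^p\\
&\le c\ell^q\int_{P'\cap S_k}b|Df|^q+cr_k^{p+\alpha}2^{k(q-p)}\int_{P'\cap S_k}|Df|^p.
\end{align*}
Put $\sigma:=m(q-p)/(p+\alpha)$. By Chebyshev's inequality,
$$r_k^{p+\alpha}2^{k(q-p)}\le c\big(2^{k\sigma}|A_k|\big)^{(p+\alpha)/m}\le c\Big(\int_Pf^\sigma\Big)^{(p+\alpha)/m}.$$
Since $f\le4f_k$ on $S_{k+1}$, summing over $P'$ and $k$ gives
$$\int_Pbf^q\le c\ell^q\int_Pb|Df|^q+c\Big(\int_Pf^\sigma\Big)^{(p+\alpha)/m}I.$$
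Condition \eqref{P} says that either $p\ge m$ or $\sigma\le p^*:=mp/(m-p)$. In case (a) the Sobolev--Poincar\'e inequality therefore gives $\int_Pf^\sigma\le c\ell^{m+\sigma}(\ell^{-m}I)^{\sigma/p}$. In case (b) it gives $\int_Pf^\sigma\le\|f\|_{L^\infty}^{\sigma-p^*}\int_Pf^{p^*}\le cI^{m/(m-p)}$. Both assertions follow.
\end{proof}

\section{Frozen integrands and their eigenvalues}\label{frozen}

Fix a cube $Q_{3R}\subset\Omega$ with $R\le1$. Taking infima and suprema over $Q_{3R}$, define
$$\varphi_-(t):=(\inf\cc)\,G(t)+(\inf a)\,t^q,\qquad\varphi(t):=(\sup\cc)\,G(t)+(\sup a+R^\alpha)\,t^q.$$
For $x\in Q_{3R}$ and $t\ge0$ we have
\begin{equation}\label{sandwich}
\varphi_-(t)\le H(x,t)\le\varphi(t)\le(1+cR^{\alpha_0})\varphi_-(t)+cR^\alpha t^q,\qquad t^p\le c\,(\varphi_-(t)+1).
\end{equation}
The extra term $R^\alpha t^q$ makes $\varphi$ uniformly elliptic, with a constant that is only logarithmic in $R$.

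\begin{lemma}\label{ell}
Let $L_1:=\max\{L,q\}$. There is $K=c\log^L(3/R)\ge1$ such that
\begin{equation}\label{ratio}
\frac1K\le\frac{t\varphi''(t)}{\varphi'(t)}\le L_1,\qquad t|\varphi'''(t)|\le c\varphi''(t)\qquad(t>0).
\end{equation}
Moreover, for all $z,z_0\in\R^{N\times n}$ and $\theta\in(0,1/2]$,
\begin{equation}\label{breg}
\big|\varphi(|z|)-\varphi(|z_0|)\big|\le c\theta\varphi(|z_0|)+cK\theta^{-1}\mathcal B_\varphi(z,z_0).
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{ratio} only the lower bound needs comment. For $t\le R^{-2\alpha/(q-p)}$ it holds for each summand of $\varphi$, by \eqref{G}. For larger $t$ we have $G'(t)\le ct^{(p+q)/2-1}\le cR^\alpha t^{q-1}$, and hence $\varphi'(t)\le ct\varphi''(t)$.

For \eqref{breg} we may assume $z_0\ne0$. The left-hand side is at most $\mathcal B_\varphi(z,z_0)+\varphi'(|z_0|)|z-z_0|$. If $|z-z_0|\le\theta|z_0|$, the last term is at most $c\theta\varphi(|z_0|)$. By \eqref{ratio}, on the ball of radius $|z_0|/2$ about $z_0$ the Hessian of $z\mapsto\varphi(|z|)$ is at least $\varphi'(|z_0|)/(cK|z_0|)$. Therefore
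$$\theta\varphi'(|z_0|)|z-z_0|\le cK\mathcal B_\varphi(z,z_0)$$
when $|z-z_0|=\theta|z_0|$. By convexity of $\mathcal B_\varphi(\cdot,z_0)$ along rays from $z_0$, the same holds when $|z-z_0|\ge\theta|z_0|$.
\end{proof}

The next computation is the classical one for systems with radial structure \cite{Uh}.

\begin{lemma}\label{bochner}
Let $v$ minimize $\int\varphi(|Dw|)\,dx$ in an open cube $Q$ with respect to its own boundary values. Then $h:=\varphi(|Dv|)+1$ is continuous in $Q$, belongs to $W^{1,2}_{\rm loc}(Q)$, and satisfies $\operatorname{div}(ADh)\ge0$ for a symmetric matrix field $A$ with eigenvalues in $[1/K,L_1]$.
\end{lemma}

\begin{proof}
By \eqref{ratio} and \cite{DSV}, $v\in C^1(Q)$. In the open set $U:=\{Dv\neq0\}$ the Euler--Lagrange system is locally uniformly elliptic, so $v\in W^{2,2}_{\rm loc}(U)$. Write $t:=|Dv|$ and $g(t):=\varphi'(t)/t$. Differentiate $\operatorname{div}(g(t)Dv)=0$ in $x_s$, test with $\zeta\partial_sv$ where $0\le\zeta\in C_c^\infty(U)$, and sum over $s$. This gives
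$$\int\big(g|D^2v|^2+g't|Dt|^2\big)\zeta\,dx+\int ADh\cdot D\zeta\,dx=0,$$
with
$$A_{ij}:=\delta_{ij}+\Big(\frac{t\varphi''(t)}{\varphi'(t)}-1\Big)\frac{\partial_iv\cdot\partial_jv}{t^2}.$$
The first integrand is at least $\varphi''(t)|Dt|^2\zeta\ge0$, and $A$ has the stated eigenvalues by \eqref{ratio}. Let $A$ be the identity outside $U$. For $k>1$ the support of $(h-k)_+$ in $Q$ lies in $U$, so $(h-k)_+$ is a subsolution in all of $Q$. Caccioppoli's inequality is uniform in $k$, and we let $k\downarrow1$.
\end{proof}

\section{Proof of Theorem \ref{t3}}

We write $E:=H(\cdot,|Du|)+1$. In Sections \ref{s41}--\ref{s44} we are in case (a) or (b) of Theorem \ref{t3}, and $\beta\in(0,\beta_*)$ is fixed. By \eqref{betas} there is $\kappa\in(0,\alpha_0]$ such that
\begin{equation}\label{kappa}
\kappa+(n\kappa+\beta)\frac{q-p}p\le\alpha\qquad\text{and, in case (b),}\qquad q(1+\kappa)\le\frac{(m-\beta)(p+\alpha)}{m-p}.
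\end{equation}
In case (b) constants may also depend on $\|u\|_{L^\infty}$. In Sections \ref{s41}--\ref{s43} we consider a cube $Q_{3R}\Subset\Omega$, centred at the origin to simplify notation, and a number $M$ such that
\begin{equation}\label{hyp}
(E)_{Q_{3R}}\le M\le R^{-\beta}.
\end{equation}
We set
$$\delta:=R^\kappa,\qquad\ell:=\delta R,\qquad\bar u:=\av u\ell,$$
and take $R$ so small that $\delta\le1/10$. The objects $\varphi_-$, $\varphi$ and $K$ are those of Section \ref{frozen}.

\subsection{Averaging}\label{s41}
By \eqref{kappa} and \eqref{hyp},
\begin{equation}\label{small}
R^{\alpha_0}\le\delta,\qquad R^\alpha(\delta^{-n}M)^{(q-p)/p}\le\delta.
\end{equation}
In $Q_{3R-\ell}$, Jensen's inequality gives $\varphi_-(|D\bar u|)+1\le\av E\ell\le c\delta^{-n}M$. By \eqref{sandwich} we then have $|D\bar u|^p\le c\av E\ell$. In particular $\bar u$ is Lipschitz, and \eqref{small} gives $R^\alpha|D\bar u|^q\le c\delta\av E\ell$. Using \eqref{sandwich} once more,
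\begin{equation}\label{jensen}
\varphi(|D\bar u|)+1\le(1+c\delta)\av E\ell\qquad\text{in }Q_{3R-\ell}.
\end{equation}

\subsection{Gluing}

\begin{lemma}\label{glue}
There is $s\in[R,2R]$ such that
$$\int_{Q_{s+\ell}}E\,dx\le\int_{Q_s}\big(\varphi(|Dv|)+1\big)\,dx+c\delta R^nM$$
for every $v\in\bar u+W^{1,q}_0(Q_s;\R^N)$.
\end{lemma}

\begin{proof}
By averaging over $s\in[R,2R]$ we find $s$ with $\int_{Q_{s+2\ell}\setminus Q_{s-\ell}}E\,dx\le c\delta R^nM$. Put
$$S:=Q_{s+\ell}\setminus Q_s,\qquad w:=u-\bar u,\qquad g:=E+\av E\ell+\varphi_-(|w|/\ell).$$
By \eqref{avgP} and Jensen's inequality,
\begin{equation}\label{shell}
\int_Sg\,dx\le c\delta R^nM=c\ell R^mM.
\end{equation}
Hence there is a measurable set $T\subset(s,s+\ell)$ with $|T|\ge\ell/2$ and the following properties. For $t\in T$ the restriction of $w$ to each face of $Q_t$ is in $W^{1,p}$, its derivatives are the tangential components of $Dw$, and
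\begin{equation}\label{face}
\int_{\partial Q_t}g\,d\mathcal H^m\le cR^mM.
\end{equation}

Let $b:=a-\inf_{Q_{3R}}a$, so that $0\le b\le\min\{a,cR^\alpha\}$. By \eqref{sandwich} and \eqref{jensen},
\begin{equation}\label{dom}
|Dw|^p+(|w|/\ell)^p+b|Dw|^q\le cg.
\end{equation}
Fix $t\in T$ and divide the faces of $Q_t$ into congruent $m$-dimensional cubes $P$ with side between $\ell$ and $2\ell$. Let $\mu_P$ be a median of $|w|$ on $P$, and apply Lemma \ref{poinc} to $f:=(|w|-\mu_P)_+$. By \eqref{face} and \eqref{dom} we have $I\le cR^mM$. In case (a), \eqref{small} gives
$$\Theta\le cR^\alpha(\delta^{-m}M)^{(q-p)/p}\le c.$$
In case (b) we have $f\le2\|u\|_{L^\infty}$, and \eqref{kappa} gives
$$\Theta\le cR^{-q(1+\kappa)}R^{(m-\beta)(p+\alpha)/(m-p)}\le c.$$
In both cases $\int_Pb(f/\ell)^q\le c\int_Pg$. Moreover $(\mu_P/\ell)^p\le c(g)_P\le c\delta^{-m}M$, and so
$$\int_Pb\,(\mu_P/\ell)^q\le cR^\alpha(\delta^{-m}M)^{(q-p)/p}\int_Pg\le c\int_Pg.$$
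Now $|w|\le f+\mu_P$ and $H(x,\tau)\le c\varphi_-(\tau)+b(x)\tau^q$. Summing over $P$, we obtain
\begin{equation}\label{goodface}
\int_{\partial Q_t}H(x,|w|/\ell)\,d\mathcal H^m\le cR^mM\qquad\text{for }t\in T.
\end{equation}

Define $\eta(x):=|T\cap(|x|_\infty,\infty)|/|T|$. Then $\eta=1$ on $Q_s$ and $\eta=0$ outside $Q_{s+\ell}$. Also $|D\eta|\le2/\ell$, and $D\eta=0$ almost everywhere on $\{|x|_\infty\notin T\}$. Let $\tilde u:=v$ in $Q_s$ and $\tilde u:=u-\eta w$ elsewhere. By \eqref{jensen}, \eqref{shell} and \eqref{goodface},
$$\int_S\big(H(x,|D\tilde u|)+1\big)\,dx\le c\int_Sg\,dx+c\int_T\int_{\partial Q_t}H(x,|w|/\ell)\,d\mathcal H^m\,dt\le c\delta R^nM.$$
The lemma follows from $\F(u,Q_{s+\ell})\le\F(\tilde u,Q_{s+\ell})$ and $H\le\varphi$.
\end{proof}

\subsection{A comparison estimate for the energy density}\label{s43}

\begin{proposition}\label{comp}
Under \eqref{hyp} there is a function $h$ on $Q_R$, satisfying the assumptions of Lemma \ref{sub}, such that
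$$(h)_{Q_R}\le cM,\qquad\fint_{Q_R}|\av E\ell-h|\,dx\le cK\sqrt\delta\,M.$$
\end{proposition}

\begin{proof}
Take $s$ from Lemma \ref{glue}, and let $v$ minimize $\int_{Q_s}\varphi(|Dw|)\,dx$ in $\bar u+W_0^{1,q}(Q_s;\R^N)$. Put $h:=\varphi(|Dv|)+1$ and $\bar h:=\varphi(|D\bar u|)+1$. Lemma \ref{bochner} applies to $h$. The minimality of $v$, \eqref{jensen}, \eqref{avg} and Lemma \ref{glue} give
$$\int_{Q_s}h\,dx\le\int_{Q_s}\bar h\,dx\le(1+c\delta)\int_{Q_s}\av E\ell\,dx\le\int_{Q_s}h\,dx+c\delta R^nM.$$
The third quantity is at most $cR^nM$, which gives the first assertion.

The chain also shows that any two of these quantities differ by at most $c\delta R^nM$. Since \eqref{jensen} is a pointwise inequality, it follows that
$$\int_{Q_s}|\av E\ell-\bar h|\,dx\le c\delta R^nM.$$
By the Euler--Lagrange system for $v$, it also follows that
$$\int_{Q_s}\mathcal B_\varphi(D\bar u,Dv)\,dx=\int_{Q_s}(\bar h-h)\,dx\le c\delta R^nM.$$
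Inequality \eqref{breg} with $\theta=\sqrt\delta$ then gives $\int_{Q_s}|\bar h-h|\,dx\le cK\sqrt\delta R^nM$.
\end{proof}

\subsection{Almost monotonicity of the averages}\label{s44}

\begin{lemma}\label{step}
Let $0<\eps\le\kappa/(8n)$. There is $R_*>0$, depending on $\data,\beta,\eps$ and, in case {\rm(b)}, on $\|u\|_{L^\infty}$, with the following property. Let $R\le R_*$, $Q_{4R}(x_0)\Subset\Omega$, $\rho:=R^{1+\eps}$ and $\rho':=\rho^{1+\eps}$. If
$$\av E\rho\le M\ \text{ in }Q_{3R}(x_0)\qquad\text{and}\qquad2^nM\le R^{-\beta},$$
then $\av E{\rho'}(x_0)\le(1+R^{\eps/2})M$.
\end{lemma}

\begin{proof}
All cubes are centred at $x_0$. For $x\in Q_{3R}$ at least a fraction $2^{-n}$ of $Q_\rho(x)$ lies in $Q_{3R}$. Hence $(E)_{Q_{3R}}\le2^nM$, and Proposition \ref{comp} provides a function $h$. Since $\rho'\ge R^{1+3\eps}$ and $\kappa\ge8n\eps$, we have
$$(R/\rho)^n\sqrt\delta\le(R/\rho')^n\sqrt\delta\le R^\eps,\qquad\ell/\rho'\le R^\eps,\qquad\rho/R=R^\eps.$$
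In $Q_{R/4}$ we have $\av{\av E\ell}\rho=\av{\av E\rho}\ell\le M$, and therefore
$$\av h\rho\le M+cK(R/\rho)^n\sqrt\delta\,M\le(1+cKR^\eps)M.$$
Lemma \ref{sub} now gives $\sup_{Q_{R/8}}h\le(1+cK^{\vartheta+1}R^\eps)M$. By \eqref{avg} and Proposition \ref{comp},
\begin{align*}
\av E{\rho'}(x_0)&\le\Big(1+\frac\ell{\rho'}\Big)^n\fint_{Q_{\rho'+\ell}}\av E\ell\,dx\\
&\le(1+cR^\eps)\Big(\sup_{Q_{R/8}}h+cK(R/\rho')^n\sqrt\delta\,M\Big)\le(1+cK^{\vartheta+1}R^\eps)M.
\end{align*}
Since $K=c\log^L(3/R)$, the last factor is at most $1+R^{\eps/2}$ for small $R$.
\end{proof}

\subsection{The Lipschitz bound}
Let $\beta$ and $Q_r\equiv Q_r(x_0)$ be as in Theorem \ref{t3}. Fix $\beta'\in(\beta,\beta_*)$. We apply Lemma \ref{step} with $\beta'$ in place of $\beta$, and with $\eps$ so small that also $3n\eps<\beta'-\beta$. Set
$$R_j:=r^{(1+\eps)^{j+1}},\qquad M_0:=2r^{-\beta-3n\eps},\qquad M_{j+1}:=(1+R_j^{\eps/2})M_j,$$
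and define radii by $t_0:=3r/4$ and $t_{j+1}:=t_j-3R_j$. If $r_0$ is small enough, then
$$R_0\le R_*,\qquad4\sum_jR_j\le r/4,\qquad M_j\le2M_0,\qquad2^{n+1}M_0\le r^{-\beta'}.$$
In particular $t_j\ge r/2$ and $2^nM_j\le R_j^{-\beta'}$ for all $j$. We claim that
$$\av E{R_{j+1}}\le M_j\quad\text{in }Q_{t_j}\qquad\text{for every }j\ge0.$$
For $j=0$ this follows from $\av E{R_1}\le(r/R_1)^n(E)_{Q_r}\le M_0$. If it holds for $j$, then Lemma \ref{step}, applied with $R=R_j$ at each point of $Q_{t_{j+1}}$, gives it for $j+1$. By Lebesgue's differentiation theorem, $E\le2M_0\le r^{-\beta_*}$ almost everywhere in $Q_{r/2}$.

\subsection{Local gradient H\"older continuity}
This last step is standard and needs no restriction on the exponents. Let $U\Subset\Omega\setminus\Sigma_u$ be open, and let $T\ge1$ be such that $|Du|\le T$ in $U$. Constants may now depend on $T$. For $Q_{3R}(x_0)\subset U$ with $R\le1$ set
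$$\psi(t):=\varphi(t)+(t-T)_+^{q+3}.$$
Considering separately the ranges $t\le T$, $T\le t\le2T$ and $t\ge2T$, we see that $\psi$ satisfies \eqref{unif} with $\Lambda$ depending only on $\data$ and $T$.

Let $v$ minimize $\int\psi(|Dw|)\,dx$ in $B_R\equiv B_R(x_0)$ with boundary values $u$, and put $\tilde\alpha:=\min\{\alpha,\alpha_0\}$. By \eqref{sandwich} and the minimality of $u$,
$$\fint_{B_R}\psi(|Du|)\,dx\le\fint_{B_R}H(x,|Du|)\,dx+cR^{\tilde\alpha}\le\fint_{B_R}\psi(|Dv|)\,dx+cR^{\tilde\alpha}.$$
The Euler--Lagrange system for $v$ and \eqref{equiv} then give
$$\fint_{B_R}|V(Du)-V(Dv)|^2\,dx\le cR^{\tilde\alpha}.$$
By \eqref{G} we have $\psi''(t)\ge t^{L-1}/c$ for $t\le2T$. Hence $|z-z_0|^{L+1}\le c|V(z)-V(z_0)|^2$ whenever $|z|,|z_0|\le T$. Together with \eqref{decay} this yields
$$\fint_{B_\rho}|Du-(Du)_{B_\rho}|^{L+1}\,dx\le c(\rho/R)^\sigma+c(R/\rho)^nR^{\tilde\alpha}.$$
We choose $\rho=R^{1+\tilde\alpha/(2n)}$ and conclude by Campanato's characterization of H\"older continuity. Theorem \ref{t3} is proved. \qed

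\section{Minimizers with large singular sets}

In this section $N=1$ and $\cc\equiv1$. Vectorial examples are obtained by adding zero components. Let $\Omega$ be a cube, and let $u_0\in W^{1,1}(\Omega)$ have finite energy. Since $G$ is superlinear and strictly convex, $\F(\cdot,\Omega)$ has a unique minimizer $u$ in $u_0+W_0^{1,1}(\Omega)$, and $u$ is a local minimizer. If $0\le u_0\le\lambda$, truncation shows that $0\le u\le\lambda$. Apart from the boundary values, the only information on $u$ that we use is $\F(u,\Omega)\le\F(u_0,\Omega)$. We recall that $G(t)\le c(p_1)(1+t^{p_1})$ for every $p_1>p$.

Symbols introduced in each subsection are local to it. Constants may depend on the parameters of the construction, but not on the amplitude $\lambda$, unless this is indicated.

\subsection{Products of Cantor sets}

\begin{proposition}\label{product}
Let $q>q_0$ and $s<n-\beta_1$. There are $0\le a\in C^{0,\alpha}$ and a Lipschitz boundary datum on $\Omega=(-1,2)^n$ for which the minimizer $u$ is bounded and $\dimH\Sigma_u>s$.
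\end{proposition}

\begin{proof}
\emph{Step 1: the Cantor set.} Let $\tau_0:=\alpha/(q-p)$. The assumption $q>q_0$ means that $\tau_0<1$ and $(p-1)\tau_0<m$. Thus $(\tau_0,(p-1)\tau_0)$ lies in the closure of the open set of pairs $(\tau,\eta)$ with
\begin{equation}\label{taueta}
0<\tau<1,\qquad\eta<m,\qquad(p-1)\tau<\eta<(q-1)\tau-\alpha.
\end{equation}
As $p\tau_0=\beta_1$, we can choose such a pair with $d:=n-\tau-\eta>\max\{s,0\}$. By density we may also require that
$$1-\tau=\frac{\log N_1}{\log B},\qquad m-\eta=\frac{m\log N_2}{\log B}$$
for some integers $N_1,N_2\ge2$ and $B\ge2\max\{N_1,N_2\}+1$.

Let $C_i\subset[0,1]$ be the set of numbers whose digits in base $B$ all belong to $\{1,3,\dots,2N_i-1\}$. Put $\mathcal K:=C_1\times C_2^m$. Let $\mu_1$ and $\mu_2$ be the natural probability measures on $C_1$ and $C_2^m$. They give mass at most $c\rho^{1-\tau}$ and $c\rho^{m-\eta}$, respectively, to balls of radius $\rho$. For $x=(x_1,x')\in\R\times\R^m$ write
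$$d_1:=\dist(x_1,C_1),\qquad d_2:=\dist(x',C_2^m),\qquad r:=\dist(x,\mathcal K)=(d_1^2+d_2^2)^{1/2}.$$
Since $|\{r<\rho\}|\le c\rho^{\tau+\eta}$,
\begin{equation}\label{integr}
\int_\Omega r^{-t}\,dx<\infty\qquad\text{for }t<\tau+\eta.
\end{equation}

\emph{Step 2: the Dirichlet problem.} Fix $\eps>0$ so small that $s_0:=d-\eps/(q-1)>\max\{s,0\}$. By \eqref{taueta}, $\omega:=(q-1)\tau-\eta+\eps>\alpha$. For $\lambda\ge1$ define
$$a:=(d_1-d_2)_+^\alpha+\lambda^{-q}r^\omega\in C^{0,\alpha}(\Omega),\qquad v(x):=\int_{-1/2}^{1/2}F(x_1+td_2)\,dt,$$
where $F$ is the distribution function of $\mu_1$. Then $0\le v\le1$, and $v$ is locally Lipschitz outside $\mathcal K$. Where $d_2>0$,
$$|Dv|\le c\,\mu_1([x_1-d_2/2,x_1+d_2/2])/d_2,$$
so that $|Dv|\le cr^{-\tau}\mathbf 1_{\{d_1\le d_2/2\}}$. Almost every line parallel to a coordinate axis misses $\mathcal K$. Hence $v\in W^{1,1}(\Omega)$ by \eqref{integr}.

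Choose $p_1\in(p,q)$ with $p_1\tau<\tau+\eta$, and let $u$ be the minimizer with datum $\lambda v$. The first summand of $a$ vanishes where $Dv\ne0$, and $q\tau-\omega=\tau+\eta-\eps$. Therefore, by \eqref{integr},
\begin{equation}\label{en1}
\F(u,\Omega)\le c\lambda^{p_1}\int_\Omega(1+r^{-p_1\tau})\,dx+c\int_\Omega r^{\omega-q\tau}\,dx\le c\lambda^{p_1}.
\end{equation}

\emph{Step 3: the variation of $u$ in the gaps is small.} For $y\in C_2^m$ and $t\in[-1,2]\setminus C_1$, let $h_y(t)$ be the mean of the trace $u(t,\cdot)$ over the ball $B(y,d_1(t)/4)\subset\R^m$. The boundary values give $h_y(-1)=0$ and $h_y(2)=\lambda$. The function $h_y$ is absolutely continuous on closed intervals disjoint from $C_1$, and
$$|h_y'(t)|\le2\fint_{B(y,d_1(t)/4)}|Du(t,x')|\,dx'.$$
On the set $\{d_2\le d_1/4\}$ we have $d_1\approx r$ and $a\ge r^\alpha/c$. By Fubini's theorem and H\"older's inequality,
\begin{align*}
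\int\!\!\int_{-1}^2|h_y'(t)|\,dt\,d\mu_2(y)&\le c\int_{\Omega\cap\{d_2\le d_1/4\}}r^{-\eta}|Du|\,dx\\
&\le c\,\F(u,\Omega)^{1/q}\Big(\int_\Omega r^{-\frac{\eta q+\alpha}{q-1}}\,dx\Big)^{1-1/q}.
\end{align*}
The last integral is finite by \eqref{integr} and the last inequality in \eqref{taueta}. By \eqref{en1} we can now fix $\lambda$ so large that the left-hand side is at most $\lambda/2$.

\emph{Step 4: the remaining variation forces a large singular set.} Call $Q=I\times J\subset\R\times\R^m$ a cell of generation $k\ge1$ if it is one of the closed cubes of side $\ell_Q=B^{-k}$ in the construction of $\mathcal K$. There are $B^{kd}$ such cells, and $\mu_2(J)=\ell_Q^{m-\eta}$. Since only odd digits occur, $\mathcal K\cap3Q\subset Q$. The shell $S_Q:=\frac52Q\setminus\frac32Q$ is connected, and $r\approx\ell_Q$ on it. These shells therefore have bounded overlap.

Let $t_\pm$ be the endpoints of $2I$, and let $y\in J\cap C_2^m$. The balls defining $h_y(t_\pm)$ have radius comparable to $\ell_Q$ and lie on $\partial(2Q)$. The trace and Poincar\'e inequalities in $S_Q$ give
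$$|h_y(t_+)-h_y(t_-)|\le c\,\ell_Q\fint_{S_Q}|Du|\,dx.$$
Let $\mathcal Q$ be a finite family of disjoint cells covering $\mathcal K$, and fix $y\in C_2^m$. The intervals $2I$, for $I\times J\in\mathcal Q$ with $y\in J$, have disjoint interiors, and these interiors cover $C_1$. Split the increment $h_y(2)-h_y(-1)=\lambda$ accordingly, integrate in $\mu_2$, and use Step 3:
\begin{equation}\label{key}
\frac\lambda2\le c\sum_{Q\in\mathcal Q}\ell_Q^{n-\eta}\fint_{S_Q}|Du|\,dx.
\end{equation}

Suppose that $\mathcal H^{s_0}(\Sigma_u\cap\mathcal K)=0$, and let $\theta>0$. Cover the compact set $\Sigma_u\cap\mathcal K$ by finitely many disjoint cells $Q_i$ with $\sum_i\ell_{Q_i}^{s_0}<\theta$. The rest of $\mathcal K$ is compact, and $Du$ is bounded in a neighbourhood of it. Cover it by cells of one large generation $k$. Their contribution to \eqref{key} is $O(B^{kd}B^{-k(n-\eta)})=O(B^{-k\tau})$, which tends to zero as $k\to\infty$.

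For the cells $Q_i$ we use H\"older's inequality and the identity $q(n-\eta)-n-\omega=(q-1)s_0$:
\begin{align*}
\sum_i\ell_{Q_i}^{n-\eta}\fint_{S_{Q_i}}|Du|\,dx&\le c\sum_i\ell_{Q_i}^{n-\eta-\frac{n+\omega}q}\Big(\int_{S_{Q_i}}r^\omega|Du|^q\,dx\Big)^{1/q}\\
&\le c(\lambda)\,\theta^{1-1/q}.
\end{align*}
For small $\theta$ this contradicts \eqref{key}. Hence $\dimH\Sigma_u\ge s_0>s$.
\end{proof}

\subsection{Trees}

\begin{proposition}\label{tree}
Let $p<m$, and let $d\in(n-p,n]$ satisfy $d<n-\beta_2$. There are $0\le a\in C^{0,\alpha}$ and a Lipschitz boundary datum on $\Omega=(-1,2)^n$ for which the minimizer is bounded and its set of discontinuity points has positive $\mathcal H^d$-measure.
\end{proposition}

\begin{proof}
\emph{Step 1: the construction.} Put $\ell_k:=2^{-kn/d}$. Start from $[0,1]^n$, and at each stage replace every cube of side $\ell_k$ by its $2^n$ corner cubes of side $\ell_{k+1}$, called its children. Generation $k$ consists of $\ell_k^{-d}$ non-overlapping cubes. The limit set $\mathcal K$ carries a probability measure $\mu$ that gives mass $\ell_k^d$ to each of them and mass at most $c\rho^d$ to balls of radius $\rho$. When $d=n$, $\mathcal K=[0,1]^n$ and $\mu$ is Lebesgue measure on it.

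The edges of generation $k$ are the segments joining the centre of a cube of generation $k$ to the centres of its children. We add to generation $0$ a root edge, joining the centre of $[0,1]^n$ to $x_*:=(-2,\frac12,\dots,\frac12)\notin\overline\Omega$. Edges of generation $k$ have length comparable to $\ell_k$.

The assumption $d<n-\beta_2$ reads $(d-1)(p+\alpha)<q(m-p)$. Together with $d>n-p$, it implies $q>p+\alpha$ and allows us to choose $\theta$ with
$$1<\frac{d-1}{m-p}<\theta<\frac{d-1+q}{m+\alpha}.$$
Next choose $\omega>0$, and then $p_1\in(p,m)$ close to $p$, so that
\begin{equation}\label{treepar}
\omega(m+\alpha)<q-p,\qquad p_1-\omega(m-p_1)<p,\qquad\theta(m-p_1)>d-1.
\end{equation}
Let $\lambda$ be large, and set $\eps:=\lambda^{-\omega}\le1/4$ and $\rho_k:=\eps\ell_k^\theta$. For an edge $\Gamma$ of generation $k$ put $\rho_\Gamma:=\rho_k$. Define on $\R^n$
$$a:=\sup_\Gamma\big(\rho_\Gamma-\dist(\cdot,\Gamma)\big)_+^\alpha,\qquad v:=\sup_\Gamma\min\Big\{1,\Big(2-\frac{\dist(\cdot,\Gamma)}{\rho_\Gamma}\Big)_+\Big\}.$$
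Then $a\in C^{0,\alpha}$ and $0\le v\le1$. Moreover $v\equiv1$ on the open set $\{a>0\}$. By \eqref{treepar},
$$\int_{\R^n}|Dv|^{p_1}\,dx\le c\sum_k\ell_k^{1-d}\rho_k^{m-p_1}\le c\eps^{m-p_1}.$$
Near $\partial\Omega$ only the root edge contributes to $v$. Thus $v$ is Lipschitz there, and vanishes on the face $\{x_1=2\}$.

Let $u$ be the minimizer with datum $\lambda v$, extended by $\lambda v$ outside $\Omega$. As $a|Dv|^q=0$, we obtain from \eqref{treepar} that
\begin{equation}\label{en2}
\F(u,\Omega)\le c+c\lambda^{p_1}\eps^{m-p_1}=o(\lambda^p)\qquad\text{as }\lambda\to\infty.
\end{equation}
For $\mu$-almost every $x$ there is exactly one cube $Q$ of generation $k$ containing $x$. Denoting its centre by $x_Q$, we set
$$U_k(x):=(u)_{B(x_Q,\rho_k/2)},\qquad W_k(x):=(u)_Q.$$

\emph{Step 2: $U_k$ is close to $\lambda$.} Let $T_\Gamma$ be the $(\rho_k/2)$-neighbourhood of an edge $\Gamma$ of generation $k$. We have $|T_\Gamma|\le c\ell_k\rho_k^m$, and $a\ge(\rho_k/2)^\alpha$ in $T_\Gamma$. Within one generation these sets have bounded overlap.

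Slide a ball along $\Gamma$, with radius varying linearly from $\rho_k/2$ to $\rho_{k+1}/2$, and differentiate the mean of $u$ over it. The means at the two ends differ by at most $c\rho_k^{-m}\int_{T_\Gamma}|Du|\,dx$. Summing over the edges of generation $k$ and using H\"older's inequality,
\begin{align*}
\|U_{k+1}-U_k\|_{L^1(\mu)}&\le c\ell_k^d\rho_k^{-m-\alpha/q}\big(\ell_k^{1-d}\rho_k^m\big)^{1-1/q}\F(u,\Omega)^{1/q}\\
&=c\Big(\eps^{-m-\alpha}\ell_k^{\,d-1+q-\theta(m+\alpha)}\F(u,\Omega)\Big)^{1/q}.
\end{align*}
The exponent of $\ell_k$ is positive. The same argument along the root edge, with constant radius, bounds $|U_0-\lambda|$ by the same expression with $k=0$. Indeed, $u\equiv\lambda$ on the part of that tube lying outside $\Omega$. By \eqref{en2} and \eqref{treepar},
$$\sup_k\|U_k-\lambda\|_{L^1(\mu)}\le c\lambda^{(p+\omega(m+\alpha))/q}=o(\lambda).$$

\emph{Step 3: $W_k$ is close to $0$.} By \eqref{en2}, $\|Du\|_{L^p(\Omega)}=o(\lambda)$. Since $u$ vanishes on a face of $\Omega$, we have $|W_0|\le c\|Du\|_{L^p(\Omega)}$. The Poincar\'e and H\"older inequalities give
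$$\|W_{k+1}-W_k\|_{L^1(\mu)}\le c\ell_k^{d+1-n}\sum_Q\int_Q|Du|\,dx\le c\ell_k^{(d-n+p)/p}\|Du\|_{L^p(\Omega)},$$
where the sum runs over the cubes of generation $k$. As $d>n-p$, we conclude that $\sup_k\|W_k\|_{L^1(\mu)}=o(\lambda)$.

\emph{Step 4: conclusion.} Let $Z\subset\mathcal K$ be the Borel set of points where the essential oscillation of $u$ on small balls tends to zero. On $Z$ we have $U_k-W_k\to0$ $\mu$-almost everywhere. By Fatou's lemma,
$$\lambda\mu(Z)\le\liminf_{k\to\infty}\int\big(|U_k-\lambda|+|W_k|\big)\,d\mu=o(\lambda).$$
For large $\lambda$ we get $\mu(\mathcal K\setminus Z)\ge1/2$, and hence $\mathcal H^d(\mathcal K\setminus Z)>0$.
\end{proof}

\subsection{Parallel tubes}

\begin{proposition}\label{tubes}
Suppose that \eqref{P} fails, and let $C\subset(0,1)^m$ be non-empty, compact and nowhere dense. There are $0\le a\in C^{0,\alpha}$ and a local minimizer on $\Omega=(0,1)^n$ which is unbounded near every point of $(0,1)\times C$.
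\end{proposition}

\begin{proof}
Since \eqref{P} fails, we have $p<m$ and we can choose $\gamma$ with
$$\frac{m+\alpha}q<\gamma<\frac{m-p}p.$$
By \eqref{G}, $\rho^mG(\rho^{-1-\gamma})\to0$ as $\rho\to0$. As $C$ is nowhere dense, we can inductively choose disjoint closed balls $\overline B(y_j,2\rho_j)\subset(0,1)^m\setminus C$ such that every point of $C$ is a limit of a subsequence of $(y_j)$, and
$$\rho_j\le2^{-j},\qquad\rho_j^mG(\rho_j^{-1-\gamma})\le2^{-j}.$$
For $x=(x_1,x')$ set
$$a(x):=\sup_j(\rho_j-|x'-y_j|)_+^\alpha,\qquad u_0(x):=\sum_j\rho_j^{-\gamma}\min\Big\{1,\Big(2-\frac{|x'-y_j|}{\rho_j}\Big)_+\Big\}.$$
Then $a\in C^{0,\alpha}$, $u_0\in W^{1,1}(\Omega)$ and $a|Du_0|^q=0$. Hence the minimizer $u$ with datum $u_0$ satisfies
$$\F(u,\Omega)\le c\sum_j\rho_j^mG(\rho_j^{-1-\gamma})\le c.$$
Let $h_j(t)$ be the mean of $u(t,\cdot)$ over $B(y_j,\rho_j/2)$. Then $h_j(0)=\rho_j^{-\gamma}$. Since $a\ge(\rho_j/2)^\alpha$ on the corresponding cylinder, for all $t\in(0,1)$ we have
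$$|h_j(t)-\rho_j^{-\gamma}|\le\Big(\int_0^1\fint_{B(y_j,\rho_j/2)}|Du|^q\,dx'\,dx_1\Big)^{1/q}\le c\rho_j^{-(m+\alpha)/q}=o(\rho_j^{-\gamma}).$$
Thus $h_j\to\infty$ uniformly on $(0,1)$, which proves the claim.
\end{proof}

\section{Theorems \ref{t1}, \ref{t2} and Corollary \ref{c1}}

We first show that, in cases (a) and (b) of Theorem \ref{t3},
\begin{equation}\label{upper}
\dimH\Sigma_u\le n-\beta_*\ \text{ if }\beta_*\le n,\qquad\Sigma_u=\emptyset\ \text{ if }\beta_*>n.
\end{equation}
Let $0<\beta<\beta_*$, and let $S\subset\Sigma_u$ be compact. By Theorem \ref{t3}, for all sufficiently small $r$,
$$\int_{Q_r(x_0)}H(x,|Du|)\,dx>r^{n-\beta}\qquad\text{for every }x_0\in S.$$
If $\beta_*>n$, we take $\beta=n$ and let $r\to0$, which shows that $S$ is empty. In general, a family of disjoint cubes $Q_r(x_i)$ with centres in $S$ has $O(r^{\beta-n})$ members. So even the upper Minkowski dimension of $S$ is at most $n-\beta$, and \eqref{upper} follows.

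Theorem \ref{t1}(i) follows from Theorem \ref{t3} and \eqref{upper}. Part (ii) is Proposition \ref{product}. Part (iii) is Proposition \ref{tubes} with a set $C$ of measure larger than $1-\eps$. Corollary \ref{c1} is the case $G(t)=t\log(1+t)$ of Theorem \ref{t1}.

For Theorem \ref{t2}, note that the number in \eqref{dimb} is $\min\{n,\max\{n-\beta_1,n-\beta_2\}\}$. The upper bound is \eqref{upper}, except when \eqref{P} fails and $\beta_2\le0$, where there is nothing to prove. Proposition \ref{product} shows that the supremum is at least $n-\beta_1$. If $p\ge m$ this suffices, because $q>p+\alpha$ gives $\beta_1<p\le\beta_2$. If $p<m$, then $q>p+\alpha$ gives $n-\beta_2>n-p$, and Proposition \ref{tree} shows that the supremum is also at least $\min\{n,n-\beta_2\}$. Finally, the inequality $(n-1-p)q>(n-1)(p+\alpha)$ means that $\beta_2<0$. We can then take $d=n$ in Proposition \ref{tree}, and the proof is complete. \qed

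\section{Further remarks}

The identity
$$\beta_2-\beta_1=\frac{(q-p-\alpha)\big(p(n-1+\alpha)-(n-1-p)q\big)}{(q-p)(p+\alpha)}$$
shows that, for $q>q_0$, the two regimes in \eqref{dimb} meet exactly at the threshold \eqref{P}. For bounded minimizers the optimal dimension therefore depends continuously on $q>q_0$. For general minimizers it jumps to $n$ when that threshold is crossed.

Three points are not settled here. We do not claim that \eqref{dim} is optimal when $q\le q_0$; in much of that range bounded minimizers are known to have no singularities at all \cite{CM2,DDP}. We do not determine whether the optimal dimensions below $n$ are attained by a single minimizer on a connected domain. Finally, when $(n-1-p)q=(n-1)(p+\alpha)$, we do not know whether a bounded minimizer can have a singular set of positive measure.

\end{document}
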